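\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{rmks*}{Remarks}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\Sac{\Sigma_{\mathrm{ac}}}
\def\tr{\operatorname{tr}}
\def\vol{\operatorname{vol}}
\def\dist{\operatorname{dist}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\y{\mathbf{y}}
\def\n{\mathbf{n}}
\def\D{\mathcal{D}}
\def\K{\mathcal{K}}
\def\V{\mathcal{V}}
\def\W{\mathcal{W}}

\begin{document}

\title{On the Threshold for Absolutely Continuous Spectrum of Almost Periodic Jacobi Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the absolutely continuous spectrum of the discrete Schr\"odinger operator with the potential $\lambda\sum_j c_j\cos 2\pi(\theta_j+n\alpha_j)$, for almost every infinite sequence of frequencies. First, we prove that if $\sum c_j\log j<\infty$, then the measure of its essential support tends to $4$, the maximum allowed by the Deift--Simon inequality, as $\lambda\to0$.

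Second, we prove that if the amplitudes decay regularly and $\sum c_j\log j=\infty$, then there is no absolutely continuous spectrum at any non-zero coupling. For $d$ equal amplitudes, we locate the transition at $\lambda=1/(d\log d)$, up to a factor $\log\log d$.
\end{abstract}

\section{Introduction}

This paper deals with the Jacobi matrices (discrete Schr\"odinger operators)
\begin{equation}\label{eq:op}
(J\psi)(n)=\psi(n-1)+\psi(n+1)+b(n)\psi(n)~,\quad n\in\N~,\quad \psi(0)=0~,
\end{equation}
with an almost periodic diagonal
\[ b(n)=b_\theta(n)=\lambda V(\theta+n\alpha)~. \]
Here $\T=\R/\Z$, the phase $\theta$ and the frequency $\alpha$ lie in $\T^\N$, and $V:\T^\N\to\R$ is continuous. The basic example is
\begin{equation}\label{eq:cos}
V(\theta)=\sum_{j=1}^\infty c_j\cos2\pi\theta_j~,\qquad c_1\ge c_2\ge\cdots\ge0~,\qquad \sum_j c_j<\infty~.
\end{equation}

Probabilities and expectations on $\T^\N$ refer to the Haar measure. We always assume that $1,\alpha_1,\alpha_2,\dots$ are rationally independent, as is the case for almost every $\alpha$. The essential support $\Sac$ of the absolutely continuous (a.c.) spectrum of $J$ is then independent of $\theta$ \cite{LS}. We denote its Lebesgue measure by $|\Sac|$, and the integrated density of states by $k(E)$.

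\vspace{2mm}

Deift and Simon \cite{DS} showed in 1983 that
\begin{equation}\label{eq:ds}
\frac{d}{dE}\big\{-2\cos\pi k(E)\big\}\ge1\quad\text{a.e.\ on $\Sac$}~,\qquad\text{and hence}\qquad|\Sac|\le4~.
\end{equation}
These inequalities were extended to general Jacobi matrices by Poltoratski and Remling \cite{PR} and by Shamis and Sodin \cite{SS}; the latter also proved upper bounds on $|\Sac|$ in terms of the distribution of the values of $b$. Such bounds leave open the question of which almost periodic potentials have a.c.\ spectrum at all.

For finitely many Diophantine frequencies and smooth $V$, the a.c.\ spectrum survives at small coupling. This goes back to Dinaburg and Sinai \cite{DiS} and Eliasson \cite{E}; see Avila \cite{A} for the global theory with one frequency, and Wang and You \cite{WY} for rough one-frequency potentials. It also survives for rapidly approximated limit periodic potentials \cite{AS}. On the other hand, Avila and Damanik \cite{AD} proved that a generic continuous $V$ has none.

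KAM theory with infinitely many independent frequencies was developed by P\"oschel \cite{P}, Bourgain \cite{B} and others, for rapidly decaying amplitudes. For instance, the class of almost periodic potentials in the reducibility theorem of Montalto and Procesi \cite{MP} corresponds to $c_j\le e^{-\sigma j^\eta}$ in (\ref{eq:cos}). Polynomial decay is the subject of the recent preprints \cite{CDZZ,TL} on invariant tori of Hamiltonian systems. We know of no earlier result that locates the threshold for a.c.\ spectrum in (\ref{eq:cos}).

Our aim is to find this threshold. Write $e(x)=e^{2\pi ix}$. For a finitely supported integer sequence $m=(m_j)$, let
\[ |m|=\sum_j|m_j|~,\qquad w(m)=\sum_j\log_2\big(1+(j+1)|m_j|\big)~, \]
and for $V(\theta)=\sum_{m\ne0}v(m)e(m\cdot\theta)$, let
\[ [V]=\sum_m|v(m)|\,|m|\,w(m)~. \]
In the example (\ref{eq:cos}), $[V]=\sum_jc_j\log_2(j+2)$.

\begin{thm}\label{thm:1}
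If $[V]<\infty$, then
\[ \EE_\alpha\big(4-|\Sac|\big)\le C\big(|\lambda|\,[V]\big)^{1/4}~, \]
where $C$ is an absolute constant. Moreover, $\lim_{\lambda\to0}|\Sac|=4$ for almost every $\alpha$.
\end{thm}

The logarithmic weight cannot be weakened. Denote
\[ X(N)=\sum_{N<j\le N^2}c_j~, \]
and call the sequence $(c_j)$ {\em regular} if $X(N^2)\ge c\,X(N)$ for some $c>0$ and all large $N$.

\begin{thm}\label{thm:2}
Let $V$ be given by (\ref{eq:cos}), where $(c_j)$ is regular and
\[ \sum_jc_j\log j=\infty~. \]
Then, for almost every $\alpha$, the operator $J$ has no absolutely continuous spectrum for any $\lambda\neq0$ and any $\theta$.
\end{thm}

\begin{rmks*}\hfill
\begin{enumerate}
\item For regular amplitudes and almost every $\alpha$, the condition $\sum c_j\log j<\infty$ is therefore necessary and sufficient for the existence of a.c.\ spectrum at some non-zero coupling. The limit of $|\Sac|$ as $\lambda\to0$ is either $4$ or $0$.
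\item The sequence $(c_j)$ is regular if $j(\log j)^ac_j$ is eventually non-decreasing for some $a$. We do not know whether regularity can be omitted in Theorem~\ref{thm:2}.
\item Theorem~\ref{thm:1} does not exclude the presence of some singular spectrum.
\end{enumerate}
\end{rmks*}

For example, the amplitudes
\[ c_j=\frac1{j\,\log^a(j+1)}~,\qquad a>1~, \]
give a.c.\ spectrum of nearly maximal measure at small coupling when $a>2$, and none at any non-zero coupling when $a\le2$.

\vspace{2mm}\noindent
Since the constant in Theorem~\ref{thm:1} does not depend on the number of frequencies, the theorem also carries information about quasi-periodic potentials. It is nearly sharp for them too.

\begin{thm}\label{thm:3}
Let $V(\theta)=\sum_{j=1}^d\cos2\pi\theta_j$ and $0<\lambda=\lambda(d)\le1/d$. As $d\to\infty$,
\[ \EE_\alpha|\Sac|\to4\quad\text{if}\quad\lambda\,d\log d\to0~,\qquad
\EE_\alpha|\Sac|\to0\quad\text{if}\quad\frac{\lambda\,d\log d}{\log\log d}\to\infty~. \]
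\end{thm}

Under Aubry duality, this operator corresponds to one on $\Z^d$ with hopping $\lambda/2$. The scale $1/(d\log d)$ agrees with Anderson's estimate \cite{An} of the localisation threshold on a lattice of large connectivity.

To prove Theorem~\ref{thm:1}, we compare a KAM iteration with a supermartingale, obtained by revealing $\alpha$ gradually along a Cauchy random walk. To prove Theorem~\ref{thm:2}, we attach to every window $[1,T]$ a Wiener norm of a product of solutions. On $\Sac$ this norm is at most a power of $\log T$, whereas the frequencies that enter at successive scales force it to satisfy a Riccati-type inequality.

\section{Preliminaries}

The letters $C,c$ denote positive constants which may change from line to line.

\subsection{Transfer matrices and Weyl functions}

Let
\[ \Phi_n(E,\theta)=\begin{pmatrix}E-b_\theta(n)&-1\\1&0\end{pmatrix}\cdots\begin{pmatrix}E-b_\theta(1)&-1\\1&0\end{pmatrix}~. \]
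Almost every $E$ at which $\Phi_n(E,\theta)$ is bounded in $n$ lies in $\Sac$ \cite{S}. The function $k$ is continuous, and $1-k(E)$ is the density of sign changes of any non-zero real solution at energy $E$ (see \cite{PF}).

For $\im z>0$, let $\psi^\pm$ be the solutions on $\Z$ at energy $z$ that decay at $\pm\infty$. The Weyl functions
\[ M_n^+=-\frac{\psi^+(n+1)}{\psi^+(n)}~,\qquad M_n^-=\frac{\psi^-(n+1)}{\psi^-(n)} \]
map the upper half-plane to itself, and
\begin{equation}\label{eq:ric}
M^+_{n-1}=-\frac1{z-b(n)+M_n^+}~,\qquad M_n^-=z-b(n)-\frac1{M_{n-1}^-}~.
\end{equation}
In particular, $|M_{n-1}^+|\le1/\im M_n^+$. Remling's theorem \cite{R} states that every right limit of a bounded potential is reflectionless on $\Sac$. By minimality, every $b_\theta$ is such a limit, so for {\em every} $\theta$ and $n$
\begin{equation}\label{eq:refl}
M_n^+(E+i0)=-\overline{M_n^-(E+i0)}\quad\text{for a.e.\ $E\in\Sac$}~.
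\end{equation}

Let $\omega_z$ denote the harmonic measure and $\dist$ the hyperbolic distance in the upper half-plane. The next lemma is a form of the value distribution argument of Breimesser and Pearson \cite{BP}.

\begin{lemma}\label{l:vd}
If $\omega_z(\Sac)\ge\omega_0>0$, then $\dist\big(M_n^+(z),-\overline{M_n^-(z)}\big)\le C(\omega_0)$ for all $\theta$ and $n$.
\end{lemma}

\begin{proof}
For an arc $S\subset\R\cup\{\infty\}$, the function $\omega_{M_n^+(z)}(S)-\omega_{-\overline{M_n^-(z)}}(S)$ is harmonic in $z$ and bounded by $1$. By (\ref{eq:refl}) its boundary values vanish a.e.\ on $\Sac$, so it is at most $1-\omega_0$ at our point. For two points far apart, a suitable arc makes this difference close to $1$.
\end{proof}

\begin{prop}\label{p:tame}
At every density point $E$ of $\Sac$,
\begin{equation}\label{eq:tame}
\sup_\theta\|\Phi_n(E,\theta)\|\le n^{o(1)}~,\qquad n\to\infty~.
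\end{equation}
\end{prop}

\begin{proof}
Let $z=E+i\epsilon$ and $h=M_n^++M_n^-$. By (\ref{eq:refl}), $\arg h-\pi/2$ is the Poisson integral of a function which is bounded by $\pi/2$ and vanishes on $\Sac$. Hence
\[ \big|\partial_\epsilon\log|h|\big|=|\partial_E\arg h|\le\frac\pi{2\epsilon}\big(1-\omega_z(\Sac)\big)=o(1/\epsilon)~. \]
Also $|h(E+i)|\ge1$, and $|h|\le C\im M_n^+$ by Lemma~\ref{l:vd}. Thus $\im M_n^+\ge\epsilon^{o(1)}$, and consequently $\dist(i,M_n^+)=o(\log1/\epsilon)$, uniformly in $n$ and $\theta$.

By (\ref{eq:ric}), the isometry $M\mapsto-1/(E-b(l)+M)$ sends $M_l^+$ to a point at distance at most $\epsilon/\im M_l^+$ from $M_{l-1}^+$. Take $\epsilon=n^{-2}$. The composition of these isometries over $1\le l\le n$ sends $M_n^+$ to within $o(1)$ of $M_0^+$, so it moves $i$ by $o(\log n)$. This displacement equals $2\log\|\Phi_n\|$.
\end{proof}

\subsection{Wiener norms, and Hardy's inequality}

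A {\em test} is a finitely supported function $U$ on $\Z^r$ such that $\widehat U(\omega)=\sum_\n U(\n)e(\n\cdot\omega)$ satisfies $\|\widehat U\|_\infty\le1$. A test satisfies $|U|\le1$. For a finite set $Q\subset\Z^r$, let
\[ \|f\|_Q=\max\Big\{\Big|\sum_\n U(\n)f(\n)\Big|\ :\ \text{$U$ is a test supported in $Q$}\Big\}~. \]
For real $f$, real tests suffice. By duality, $\|f\|_Q$ is the least total variation of a measure on $\T^r$ whose Fourier coefficients agree with $f$ on $Q$. The norm is therefore submultiplicative, multiplicative on tensor products, and increasing in $Q$, and
\begin{equation}\label{eq:edge}
\max_Q|f|\le\|f\|_Q\le\sum_Q|f|~,\qquad\|f\|_{Q\cup\{\n\}}\le2\|f\|_Q+|f(\n)|~.
\end{equation}

\begin{lemma}\label{l:hardy}
Let $T,R\in\N$ and $I_k=(kT,(k+1)T]$. If $f(n)=0$ for $n\le0$, then
\[ \sum_{k=1}^R\frac{\|f\|_{I_k}}k\le C\,\|f\|_{[-4RT,4RT]}~. \]
\end{lemma}

\begin{proof}
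Multiplying $f$ by a de la Vall\'ee Poussin trapezoid, we get a finitely supported $g$ which vanishes for $n\le0$, equals $f$ on $[1,2RT]$, and satisfies $\|\widehat g\|_1\le3\|f\|_{[-4RT,4RT]}$. Fix a smooth $\chi$ supported in $(-1,2)$ and equal to $1$ on $[0,1]$, and let $\chi_k(n)=\chi(n/T-k)$. By Poisson summation, the function $n\mapsto\sum_ke(ks)\chi_k(n)$ is a combination of exponentials whose coefficients have $\ell^1$ norm at most $C$, uniformly in $s$. Hence
\[ \int_\T\int_\T\Big|\sum_{k\ge-1}e(ks)\,\widehat{\chi_kg}(\omega)\Big|\,ds\,d\omega\le C\|\widehat g\|_1~. \]
Now apply Hardy's inequality $\sum_{k\ge0}|a_k|/(k+1)\le\pi\int|\sum_{k\ge0}a_ke(ks)|\,ds$ for each $\omega$, and note that $\|f\|_{I_k}\le\|\widehat{\chi_kg}\|_1$.
\end{proof}

\subsection{The choice of phases}

Consider finitely many numbers $a_j>0$ with $\sum a_j=X$ and $\sum a_j^2\le C/N$. By Chebyshev's inequality, the condition
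\begin{equation}\label{eq:equi}
\Big|\sum_ja_je(n\alpha_j)\Big|\le N^{-1/3}\qquad\text{for }0<|n|\le2N^{1/10}
\end{equation}
holds outside a set of $\alpha$ of measure $O(N^{-1/5})$.

\begin{lemma}\label{l:phase}
Assume (\ref{eq:equi}), with $N$ large. If $u$ is real, is supported in $|n|\le N^{1/10}$, and satisfies $\|\widehat u\|_\infty\le X$, then there are phases $\theta_j$ such that
\[ \Big|\sum_ja_j\cos2\pi(\theta_j+n\alpha_j)-u(n)\Big|\le N^{-1/5}\qquad\text{for }|n|\le N^{1/10}~. \]
\end{lemma}

\begin{proof}
Choose independent random phases with $\EE\,e(\theta_j)=\widehat u(-\alpha_j)/X$. Then
\[ \EE\sum_ja_je(\theta_j+n\alpha_j)=\sum_l\frac{u(l)}X\sum_ja_je((n-l)\alpha_j)=u(n)+O(N^{1/10-1/3})~. \]
The variances are $O(1/N)$, so with positive probability all these sums are within $N^{-1/3}$ of their means.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}

In this section all constants are absolute, and $\delta>0$ is sufficiently small. We treat the rotation number $x\in(0,1)$ as an additional frequency, with index $j=0$, and write $\beta=(x,\alpha)$. The modes $m$ now have coordinates $j\ge0$. Let
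\[ \mathcal R_t=\big\{m:\ \|m\cdot\beta\|_\T\le2^{-t}|m|\big\}~,\qquad t=0,1,2,\dots~, \]
where $\|\cdot\|_\T$ is the distance to $\Z$. Note that $\mathcal R_0$ contains all modes. At step $t$ of the iteration we shall remove the modes outside $\mathcal R_{t+1}$. The complete elimination of non-resonant modes at each step follows Koch \cite{K} and Hou and You \cite{HY}, and the use of the rotation number as a parameter is classical \cite{DiS,E}. The new ingredient is the following estimate, in which $f^{*r}$ denotes a convolution power.

\begin{lemma}\label{l:maj}
Let $f\ge0$ be a function on the non-zero modes such that $\sum f(m)|m|w(m)\le\delta^{5/2}$. Then every $\beta$ outside a set of measure $C\delta$ has the following property. Suppose that $f_0,\dots,f_t$ are non-negative, $f_s$ is supported in $\mathcal R_s\setminus\{0\}$, $f_0\le f$, and
\begin{equation}\label{eq:maj}
f_{s+1}\le(1+C_0\mu_s)\sum_{r\ge1}(8\cdot2^s)^{r-1}f_s^{*r}\quad(s<t)~,\qquad\mu_s=2^s\sum_mf_s(m)~,
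\end{equation}
where $C_0$ is a fixed constant. Then $\mu_0+\dots+\mu_t\le C\delta$.
\end{lemma}

\begin{proof}
The function $\tau(m)=(3+\log_2\delta^{-1})\,w(m)$ is subadditive. Since $|m|\le2^{w(m)}$, the event $\|m\cdot\beta\|_\T\le2^{-\tau(m)}|m|$ has probability at most $2\delta\,4^{-w(m)}$ for $m\ne0$, and $\sum_m4^{-w(m)}<\infty$. Discarding a set of measure $C\delta$, we may assume that
\begin{equation}\label{eq:dioph}
m\in\mathcal R_s\setminus\{0\}\quad\Longrightarrow\quad s<\tau(m)~.
\end{equation}

{\em A martingale.} Let $\beta$ be uniformly distributed. Let $\xi_1,\xi_2,\dots$ be sequences whose coordinates are standard Cauchy variables, independent of each other and of $\beta$. Set
\[ \beta^s=\beta+\sum_{r>s}2^{-r}\xi_r\pmod1~. \]
Then $\beta^0$ is uniform and independent of the $\xi_r$. Let $\mathcal F_s$ be generated by $\beta^0,\xi_1,\dots,\xi_s$, so that $\beta^s$ is $\mathcal F_s$-measurable. The Cauchy density of scale $y$ on $\T$ is
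\[ p_y(u)=\frac{\coth\pi y}{1+\sin^2\pi u/\sinh^2\pi y}~. \]
The variable $m\cdot\xi_r$ is Cauchy of scale $|m|$, and $p_y*p_y=p_{2y}$. Therefore
\[ P_s(m)=|m|\,p_{2^{-s}|m|}(m\cdot\beta^s)~,\qquad m\ne0~, \]
is a martingale with mean $|m|$. Put $K_s(m)=|m|+2^s$. The formula for $p_y$ shows that $P_s\le K_s$, and that
\begin{equation}\label{eq:low}
P_s(m)\ge\frac{K_s(m)}{2\pi(2+|\xi|)^2}\qquad\text{if }m\in\mathcal R_s\setminus\{0\}~,
\end{equation}
where $\xi=2^s|m|^{-1}\sum_{r>s}2^{-r}m\cdot\xi_r$ is standard Cauchy and independent of $\beta$.

{\em An adapted majorant.} Let $C_1$ be a constant to be specified below. Define functions on the non-zero modes by $a_0=f$ and
\[ h_s=a_sP_s\mathbf 1_{\{s<\tau\}}~,\qquad a_{s+1}=a_s+\frac1{K_s}\sum_{r\ge2}C_1^r\,h_s^{*r}~. \]
Let $H_s=\sum_mh_s(m)$ and $\Psi_s=\sum_mh_s(m)(2\tau(m)-s)$. Then $H_s\le\sum\tau h_s\le\Psi_s$, and $\sum\tau\,h_s^{*r}\le rH_s^{r-1}\Psi_s$ by subadditivity. As $a_{s+1}$ is $\mathcal F_s$-measurable, on the event $\Psi_s\le\delta$ we have
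\[ \EE[\Psi_{s+1}\mid\mathcal F_s]\le\Psi_s-H_s+2\Psi_s\sum_{r\ge2}rC_1^rH_s^{r-1}\le\Psi_s-\tfrac12H_s~. \]
Hence $\Psi_s+\frac12\sum_{r<s}H_r$, stopped when it first exceeds $\delta$, is a non-negative supermartingale. Its initial mean is $2\sum f(m)|m|\tau(m)\le\delta^2$. So the event $\mathcal G$ that it never exceeds $\delta$ has probability at least $1-\delta$, and $\sum_sH_s\le2\delta$ on $\mathcal G$.

{\em Comparison.} Discarding another set of measure $2\delta$, we fix $\beta$ with $\PP(\mathcal G\mid\beta)\ge1/2$. Let $\EE'$ be the expectation conditioned on $\beta$ and $\mathcal G$, and let $\langle Z\rangle=\exp\EE'\log Z$. This geometric mean is multiplicative and superadditive, and $\langle Z\rangle\le\EE'Z$. By (\ref{eq:low}), $\langle P_s\rangle\ge c_0K_s$ on $\mathcal R_s\setminus\{0\}$, where $c_0\in(0,1)$ does not depend on $C_1$. We choose $C_1=16/c_0$.

We claim that
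\[ \Pi_s:=\prod_{r<s}(1+C_0\mu_r)\le2\qquad\text{and}\qquad f_s\le\Pi_s\langle a_s\rangle~. \]
This is true for $s=0$. If it holds up to $s$, then $K_sf_s\le(2/c_0)\langle h_s\rangle$ by (\ref{eq:dioph}), and similarly at earlier steps. Therefore
\[ \mu_0+\dots+\mu_s\le\frac2{c_0}\,\EE'\sum_{r\le s}H_r\le\frac{4\delta}{c_0}~, \]
which gives $\Pi_{s+1}\le2$. Next, the function $2^{-s}K_s(m)=1+2^{-s}|m|$ is submultiplicative, so
\[ K_s\,(8\cdot2^s)^{r-1}f_s^{*r}\le8^{r-1}(K_sf_s)^{*r}\le C_1^r\langle h_s\rangle^{*r}\le C_1^r\langle h_s^{*r}\rangle~. \]
Using this in (\ref{eq:maj}) for $r\ge2$, we get $f_{s+1}\le\Pi_{s+1}\langle a_{s+1}\rangle$. The claim and the lemma follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Let $|\lambda|\le\lambda_0$ and $\delta=(\lambda_0[V])^{1/4}$; we may assume that $\delta$ is small. Consider $x\in(0,1)$ with $\sin\pi x\ge\delta$. Write a non-zero real solution at energy $E$ as
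\[ \psi(n)=2\re\big(\zeta_ne^{i\pi xn}\big)~,\qquad\psi(n-1)=2\re\big(\zeta_ne^{i\pi x(n-1)}\big)~. \]
Then $\zeta_{n+1}=(I+F(nx,\theta+n\alpha))\zeta_n$, where $F$ is the real-linear map
\begin{equation}\label{eq:F}
F(\theta_0,\theta)\,\zeta=\frac{E-2\cos\pi x-\lambda V(\theta)}{2i\sin\pi x}\,\big(\zeta+e(-\theta_0)\bar\zeta\,\big)~.
\end{equation}
We have $\det(I+F)=1$. If $\|F\|_\infty\le\frac1{10}\sin\pi x$, the increments of $\pi xn+\arg\zeta_n$ lie in $(0,\pi)$, and counting the sign changes of $\psi$ yields
\begin{equation}\label{eq:rot}
\lim_{n\to\infty}\frac1n\sum_{l=1}^n\arg\frac{\zeta_{l+1}}{\zeta_l}=\pi\big(1-k(E)-x\big)~.
\end{equation}
Choose $E$ with $k(E)=1-x$, so that this rotation number vanishes. By the min-max principle, $|E-2\cos\pi x|\le\|\lambda V\|_\infty\le\delta^4$. The non-constant Fourier coefficients of $F$ are thus bounded in norm by a function $f$, independent of $x$, $E$ and $\lambda$, with $\sum f(m)|m|w(m)\le C\delta^3$. Assume that $\beta=(x,\alpha)$ has the property of Lemma~\ref{l:maj} for this $f$.

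{\em The iteration.} Let $\mathcal A$ be the algebra of real $2\times2$ matrix functions of the form $\zeta\mapsto a(\theta)\zeta+e(-\theta_0)a'(\theta)\bar\zeta$, normed by the sum of the operator norms of the Fourier coefficients. Fourier multipliers that preserve real functions preserve this form. Let $S$ be the translation by $\beta$. Starting from $F_0=F$, we construct $F_t,Y_t\in\mathcal A$ such that $\widehat F_t$ is supported in $\mathcal R_t$ and
\begin{equation}\label{eq:step}
(I+F_t)(I+Y_t)=(I+SY_t)(I+F_{t+1})~.
\end{equation}
We also require that the functions $f_t(m)=\|\widehat F_t(m)\|$, $m\ne0$, satisfy (\ref{eq:maj}), and that
\begin{equation}\label{eq:size}
\|Y_t\|+2^t\|F_{t+1}\|\le C\mu_t~.
\end{equation}

Suppose that $F_0,\dots,F_t$ have been constructed. By Lemma~\ref{l:maj}, $F_t=O(\delta)$ and $B_t=(I+Y_0)\cdots(I+Y_{t-1})=I+O(\delta)$. Since $B_t$ conjugates $I+F$ to $I+F_t$, the latter has rotation number zero, and $\log\det(I+F_t)$ has mean zero. The constant term of $F_t$ is multiplication by a complex number $\nu$, and the other terms have total norm $2^{-t}\mu_t$. Hence both $\arg(1+\nu)$ and $\log|1+\nu|$ are $O(2^{-t}\mu_t)$, that is,
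\begin{equation}\label{eq:nu}
|\nu|\le C\,2^{-t}\mu_t~.
\end{equation}

Let $\mathcal P$ be the projection onto the modes in $\mathcal R_{t+1}$. We look for $F_{t+1}=\mathcal PG$ and $Y_t=(S-1)^{-1}(1-\mathcal P)G$; note that $\|\widehat Y_t(m)\|\le2^{t-1}\|\widehat G(m)\|$. Equation (\ref{eq:step}) becomes
\[ G=F_t+F_tY_t-(SY_t)F_{t+1}~. \]
We solve it by a series of terms homogeneous in $F_t$. With $\tilde f=f_t+|\nu|\mathbf 1_{\{0\}}$, the series is majorised by that for the equation $g=\tilde f+2^tg*g$, whose coefficients are the Catalan numbers. It therefore converges, and
\[ \|\widehat G(m)\|\le\sum_{r\ge1}(4\cdot2^t)^{r-1}\tilde f^{*r}(m)~. \]
Together with (\ref{eq:nu}), this gives (\ref{eq:size}). For $m\ne0$ the right-hand side equals
\[ \sum_{r\ge1}\frac{(4\cdot2^t)^{r-1}f_t^{*r}(m)}{(1-4\cdot2^t|\nu|)^{r+1}}~, \]
which gives (\ref{eq:maj}). This completes the induction. In the limit we obtain $B=I+O(\delta)$ with $(I+F)B=SB$. In particular, all solutions at energy $E$ are bounded.

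{\em The measure estimate.} Keep $x$ and $B$ fixed, consider a nearby energy $E'$, and let $\kappa=(E'-E)/(2\sin\pi x)$. For a solution at energy $E'$, the vectors $\eta_n=B(nx,\theta+n\alpha)^{-1}\zeta_n$ satisfy
\[ \arg\frac{\eta_{n+1}}{\eta_n}=-\kappa\Big(1+\re\frac{e(-nx)\bar\eta_n}{\eta_n}+O(\delta)\Big)+O(\kappa^2)~. \]
The ratio $\bar\eta_n/\eta_n$ changes by $O(\kappa)$ in one step. By summation by parts, the oscillating term in the brackets has average $O(\kappa/\delta)$. Hence (\ref{eq:rot}) implies
\begin{equation}\label{eq:rev}
\limsup_{E'\to E}\frac{|2\cos\pi k(E')-2\cos\pi k(E)|}{|E'-E|}\le1+C\delta~,
\end{equation}
so that (\ref{eq:ds}) is nearly an equality at $E$.

Now fix $\alpha$. Let $\mathcal X$ be the set of $x$ to which the above applies, and let $\mathcal E=\{E:1-k(E)\in\mathcal X\}$. Then $\mathcal E\subset\Sac$ up to a null set. The function $-2\cos\pi k$ maps $\mathcal E$ onto $\{2\cos\pi x:x\in\mathcal X\}$, and by (\ref{eq:rev}) it increases the measure of $\mathcal E$ by a factor of at most $1+C\delta$. Therefore
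\[ 4-|\Sac|\le C\delta+2\pi\,|(0,1)\setminus\mathcal X|~. \]
The right-hand side is the same for all $|\lambda|\le\lambda_0$, and its expectation is at most $C\delta$. This proves the first assertion. The second follows by summing these expectations over $\lambda_0=2^{-n}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:2}}

Shifting all phases by $1/2$ changes the sign of $V$, so we may take $\lambda>0$. Given $\alpha$, call $(E,\lambda)$ {\em tame} if $E\ne0$, $\lambda>0$, and (\ref{eq:tame}) holds. By Proposition~\ref{p:tame}, it suffices to show that for almost every $\alpha$ there are no tame pairs.

The scales $T$ and $N$ in this section are always of the form $2^{2^i}$. Regularity implies that $X(N)\ge(\log N)^{-C}$ for large $N$. Since $c_j\le C/j$, we have $\sum_{j>N}c_j^2\le C/N$. By the Borel--Cantelli lemma, we may assume that (\ref{eq:equi}) holds for the family $(c_j)_{N<j\le N^2}$ for all large $N$. Constants may depend on $(c_j)$, $\alpha$, $E$ and $\lambda$, but not on $\theta$ or $T$.

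\subsection{The volume of the set of first variations}

Let $p,q$ be real solutions at energy $E$, and let
\[ s(n,n')=p(n)q(n')-q(n)p(n')~,\qquad\y(n)=\begin{pmatrix}pq&q^2\\-p^2&-pq\end{pmatrix}(n)\in\mathfrak{sl}_2(\R)~. \]
We normalise $p,q$ by $s(n,n+1)=1$. Another choice of $p,q$ leaves $s$ unchanged and conjugates $\y$ by an element of $SL_2(\R)$. If a solution for the potential $b+u$ is written at the sites $n-1,n$ as a combination of $p$ and $q$ with coefficients $\xi(n)\in\R^2$, then
\begin{equation}\label{eq:var}
\xi(n+1)=\big(I+u(n)\y(n)\big)\xi(n)~.
\end{equation}
For an interval $I$, consider the symmetric convex set
\[ \K(I)=\Big\{\sum_nu(n)\y(n)\ :\ \text{$u$ is a real test supported in $I$}\Big\}~. \]
The form $\Lambda(Y_1,Y_2,Y_3)=\tr(Y_1[Y_2,Y_3])$ is a volume form on $\mathfrak{sl}_2(\R)$. Let $\vol\K$ be the maximum of $|\Lambda|$ on $\K^3$; a triple attaining it will be called maximal. If $\vol\K>0$, a maximal triple is a basis in which the coordinates of all elements of $\K$ lie in $[-1,1]$.

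Set
\[ \D(n_1,n_2,n_3)=\Lambda\big(\y(n_1),\y(n_2),\y(n_3)\big)=2\,s(n_1,n_2)\,s(n_2,n_3)\,s(n_3,n_1)~. \]
This is a polynomial in the values of $E-b$ between the extreme $n_i$. Expanding $\y$ in a maximal triple, we see that
\begin{equation}\label{eq:vol}
\vol\K(I)\le\|\D\|_{I^3}\le6\vol\K(I)~.
\end{equation}
Write $\partial_l=\partial/\partial b(l)$, $I_k=(kT,(k+1)T]$ and $Q=[-4T^2,4T^2]$, and define
\[ \V_T(\theta)=\|\D\|_{I_0^3}~,\qquad\W_T(\theta)=\big\|(l,\n)\mapsto\partial_l\D(\n)\big\|_{Q^4}~. \]
As $|\D(1,2,3)|=2|E-b(2)|$, we have
\begin{equation}\label{eq:base}
\EE_\theta\V_T\ge2|E|\qquad(T\ge3)~.
\end{equation}
We shall prove incompatible upper and lower bounds on $\V_T$.

\subsection{The upper bound}

We shall use twice the following identities. If $\psi$ is a solution, $a(n)=E-b(n)$, and $\rho(n)=\psi(n)\psi(n+1)$, then
\begin{equation}\label{eq:id}
\begin{split}
\rho(n)+\rho(n-1)&=a(n)\psi(n)^2~,\\
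2a(n)\rho(n)&=a(n)^2\psi(n)^2+\psi(n+1)^2-\psi(n-1)^2~.
\end{split}
\end{equation}

\begin{lemma}\label{l:hyp}
If $E\ne0$, the set $\K(I)$ contains a matrix with real eigenvalues $\pm\mu$, where $\mu^4\ge c\vol\K(I)$.
\end{lemma}

\begin{proof}
We may assume that $\vol\K(I)>0$. By John's theorem there is an ellipsoid $\mathcal O$ with $\mathcal O\subset\K(I)\subset\sqrt3\,\mathcal O$. Diagonalise its quadratic form together with the form $\tr Y^2$, which has signature $(2,1)$. After a change of $p,q$, the ellipsoid has conjugate semi-axes
\[ \mu_1\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\mu_2\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\mu_3\begin{pmatrix}0&1\\-1&0\end{pmatrix}. \]
Let $\mu=\max(\mu_1,\mu_2)$. Since $\vol\K(I)\le C\mu_1\mu_2\mu_3$, it suffices to prove that $\mu_3\le C\mu^2$.

Put $\psi=q+ip$. The coordinates of $\y$ along the three matrices above are $\frac12\im\psi^2$, $\frac12\re\psi^2$ and $\frac12|\psi|^2$. Hence $\|\psi^2\|_I\le C\mu$ and $\mu_3\le\||\psi|^2\|_I$. Also $|\psi|^2=-\im(\rho\,\bar\psi^2)$, so we only need to show that $\|\rho\|_I\le C\mu$.

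By (\ref{eq:edge}) and the eigenvalue equation, $\|\psi^2(\cdot+l)\|_I\le C_l\mu$ for each $l$. The norm of $a$ is bounded on all intervals. Thus (\ref{eq:id}) shows that $\rho(\cdot+l)-(-1)^l\rho$ and $a(\cdot+l)\rho(\cdot+l)$ have norm at most $C_l\mu$, whence
\[ \big\|\big(E-b(\cdot+l)\big)\rho\big\|_I\le C_l\,\mu~. \]
Average this over $1\le l\le l_0$. For a sufficiently large $l_0$, independent of $I$ and $\theta$,
\[ \Big\|\frac1{l_0}\sum_{l=1}^{l_0}b(\cdot+l)\Big\|_I\le\lambda\sum_jc_j\Big|\frac1{l_0}\sum_{l=1}^{l_0}e(l\alpha_j)\Big|\le\frac{|E|}2~, \]
and we get $\|\rho\|_I\le C\mu$.
\end{proof}

\begin{prop}\label{p:up}
If $(E,\lambda)$ is tame, then $\PP_\theta\{\V_T\ge(\log T)^C\}<1/2$ for some $C$ and all large $T$.
\end{prop}

\begin{proof}
Suppose that the probability is at least $1/2$, with $C$ and $T$ large. Let $L=T^{51}$ and $N=T^{1024}$. By tameness, the transfer matrices of every $b_\theta$ over intervals of length at most $LT$ have norm at most $T^{1/4}$.

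With probability at least $1/3$, at least $L/4$ of the intervals $I_0,\dots,I_{L-1}$ satisfy $\|\D\|_{I_k^3}\ge(\log T)^C$. With probability close to one, the contribution of the indices $N<j\le N^2$ to $b_\theta$ is at most $N^{-1/5}$ on $[1,LT]$. Fix $\theta$ with both properties. By (\ref{eq:vol}), Lemma~\ref{l:hyp} and the lower bound on $X(N)$, each of these intervals supports a real $u_k$ such that
\[ \|\widehat u_k\|_\infty\le\lambda X(N)\le1~,\qquad Y_k=\sum_nu_k(n)\y(n)\ \text{ has eigenvalues }\pm\log T~. \]
Take $p,q$ with the standard initial conditions at the origin. Then $\sum|u_k(n)|\|\y(n)\|\le T^2$. A ball of radius $T^2$ in $\mathfrak{sl}_2(\R)$ is covered by $O(T^{36})$ sets of diameter $T^{-10}$. So there are $L'=T^{14}$ indices $k$ for which $Y_k$ is within $T^{-10}$ of a single matrix $Y$ with eigenvalues $\pm\log T$. Let $u$ be the average of the corresponding $u_k$.

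For the perturbation $u$, the product of the matrices (\ref{eq:var}) over each selected interval is $e^{Y/L'}+O(T^{-10}/L')$. Since $\|e^{tY}\|\le T^3$ for $0\le t\le1$, the product over $[1,LT]$ is $e^Y+O(T^{-4})$, and its norm is at least $T-1$. The transfer matrix of $b_\theta+u$ over $[1,LT]$ therefore has norm at least $(T-1)T^{-1/4}$.

On the other hand, $\|\widehat u\|_\infty\le\lambda X(N)$. By Lemma~\ref{l:phase}, we can change the phases with indices $N<j\le N^2$ to obtain $\theta'$ such that $|b_{\theta'}-b_\theta-u|\le CN^{-1/5}$ on $[1,LT]$. The same transfer matrix then has norm at most $2T^{1/4}$, a contradiction.
\end{proof}

\subsection{The lower bound}

The next lemma is the source of the factor $\log j$ in Theorem~\ref{thm:2}.

\begin{lemma}\label{l:W}
If $\PP_\theta\{\V_T\ge v\}\ge0.9$ for some $v>0$, then $\EE_\theta\W_T\ge c\,v^{4/3}\log T$.
\end{lemma}

\begin{proof}
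We start with linear algebra. For any two triples in $\mathfrak{sl}_2(\R)$,
\begin{equation}\label{eq:gram}
\big|\det(\tr Z_iZ_j')_{i,j=1}^3\big|=c\,|\Lambda(Z_1,Z_2,Z_3)\,\Lambda(Z_1',Z_2',Z_3')|~.
\end{equation}
It follows that $|\Lambda([Z_1,Z_2],[Z_2,Z_3],[Z_3,Z_1])|=c\,\Lambda(Z_1,Z_2,Z_3)^2$. Let $\K,\K'$ be symmetric convex sets with $\vol\ge v/6$. Their John ellipsoids have a common system of conjugate directions. Hence there are $Z_i\in\K$ and $t_iZ_i\in\K'$ such that $|\Lambda|\ge cv$ on both triples, and then
\[ |\Lambda([Z_1,t_2Z_2],[Z_2,t_3Z_3],[Z_3,t_1Z_1])|\ge cv^2~. \]
Apply this to two pairs of sets, and then use (\ref{eq:gram}). We find that any four such sets contain elements $Y_1,\dots,Y_4$, respectively, with
\begin{equation}\label{eq:four}
\big|\tr\big([Y_1,Y_2][Y_4,Y_3]\big)\big|\ge c\,v^{4/3}~.
\end{equation}
By multilinearity, $Y_1,Y_2,Y_3$ can be taken from prescribed maximal triples, at the cost of a factor $27$.

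Call $I_k$ good if $\|\D\|_{I_k^3}\ge v$, and suppose that $I_{-1}$ and $I_0$ are good. Let $Y_1,Y_2$ belong to a fixed maximal triple of $\K(I_{-1})$, and $Y_3$ to one of $\K(I_0)$. Let $u_1,u_2,u_3$ be tests that produce them, and set
\[ f(n)=\sum_{n_1,n_2,l}u_1(n_1)u_2(n_2)u_3(l)\,\partial_l\D(n_1,n_2,n)~. \]
Then $\|f\|_Q\le\W_T$. If $p,q$ are kept fixed to the left of $l$, (\ref{eq:var}) gives $\partial_l\y(n)=\mathbf 1_{\{n>l\}}[\y(n),\y(l)]$. Therefore
\[ f(n)=0\quad(n\le0)~,\qquad f(n)=\tr\big([Y_1,Y_2][\y(n),Y_3]\big)\quad(n>T)~. \]
By (\ref{eq:four}), for each good $I_k$ with $k\ge1$, one of the $27$ functions $f$ satisfies $\|f\|_{I_k}\ge cv^{4/3}$. Lemma~\ref{l:hardy} with $R=T$ yields
\[ \W_T\ge c\,v^{4/3}\sum_{k=1}^T\frac1k\,\mathbf 1\{I_{-1},I_0,I_k\text{ are good}\}~. \]
Each of these events has probability at least $0.7$.
\end{proof}

We now show that the first variation of $\D$ caused by a new block of frequencies is added, without cancellation, to the norm of $\D$ on a longer interval.

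\begin{prop}\label{p:grow}
Let $A$ be a sufficiently large absolute constant which is a power of two, and put $N=T^A$, $T'=N^{32}$. For almost every $\alpha$, every tame $(E,\lambda)$, and all large $T$,
\[ \PP_\theta\Big\{\V_{T'}\ge\Big(1-\frac1T\Big)\Big(\EE_\theta\V_T+\frac{\lambda X(N)}2\,\EE_\theta\W_T\Big)\Big\}\ge1-\frac1T~. \]
\end{prop}

\begin{proof}
The exponents in the expressions $T^C$ below are absolute and do not depend on $A$. Let $\sigma=(E,\lambda,\alpha)$, and let $\sigma^\circ=(E^\circ,\lambda^\circ,\alpha^\circ)$ be obtained by rounding every coordinate down to a multiple of $N^{-3}$. Let $\D^\circ$, $\V_T^\circ$, $\W_T^\circ$ correspond to the energy $E^\circ$ and the truncated potential
\[ b^\circ(n)=\lambda^\circ\sum_{j\le N}c_j\cos2\pi(\theta_j+n\alpha_j^\circ)~. \]
Choose real tests $U_0$ on $I_0^3$ and $U$ on $Q^4$ such that
\[ \sum_\n U_0(\n)\D^\circ(\n)=\V_T^\circ~,\qquad\sum_{l,\n}U(l,\n)\,\partial_l\D^\circ(\n)=\W_T^\circ~. \]
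We choose them as Borel functions of $E^\circ$, $\lambda^\circ$ and $(\theta_j,\alpha_j^\circ)_{j\le N}$ only. Define
\[ G_\sigma(\theta)=\sum_\n\Big(U_0(\n)+\sum_{N<j\le N^2}\sum_le(-\theta_j-l\alpha_j)\,U(l,\n)\Big)\D(\n)~, \]
where $\D$ is computed with the full potential and the parameters $\sigma$.

{\em Step 1: the mean of $G_\sigma$.} For large $T$ we have $|E|,\lambda\le T$, and all transfer matrices of all $b_\theta$ inside $Q$ have norm at most $T$. If $E-b_\theta$ is changed by at most $N^{-1/4}$ on $Q$, these norms stay below $2T$. In this range $\D$ and its first two derivatives are $O(T^C)$ on $Q^3$. In particular,
\begin{equation}\label{eq:G}
|G_{\sigma^\circ}|\le N^3~,\qquad|G_\sigma-G_{\sigma^\circ}|\le T^C/N~.
\end{equation}

Fix $\theta_1,\dots,\theta_N$, and let $\EE'$ denote the average over the remaining phases. By Chebyshev's inequality, $E-b_\theta$ and $E^\circ-b^\circ$ differ by $O(TN^{-1/3})$ on $Q$, outside an event of probability $O(T^2N^{-1/3})$. So the above bounds apply to $\D^\circ$ too, and
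\begin{equation}\label{eq:DD}
\EE'|\D-\D^\circ|+\EE'|\partial_l\D-\partial_l\D^\circ|=O(T^CN^{-1/3})~.
\end{equation}
For $N<j\le N^2$, expand $\D$ to first order in the $j$-th term of the potential and integrate over $\theta_j$. Using (\ref{eq:DD}) and $c_j\le C/N$, we get
\[ \EE'\big[e(-\theta_j-l\alpha_j)\D\big]=\frac{\lambda c_j}2\sum_{l'\in Q}e((l'-l)\alpha_j)\,\partial_{l'}\D^\circ+O(c_jT^CN^{-1/3})~. \]
After summation over $j$, the terms $l'\ne l$ contribute $O(T^CN^{-1/3})$ by (\ref{eq:equi}). Applying the tests, and then (\ref{eq:DD}) once more, we obtain
\begin{equation}\label{eq:mean}
\EE_\theta G_\sigma=\EE_\theta\V_T+\frac{\lambda X(N)}2\,\EE_\theta\W_T+O(T^CN^{-1/3})~.
\end{equation}

In the next two steps $E^\circ,\lambda^\circ$ are fixed, both $\alpha$ and $\theta$ are random, and tameness is not used. Let $L=N^{30}$.

{\em Step 2: time averages.} Condition on $\alpha^\circ$, which determines the function $G_{\sigma^\circ}$. For every $m\ne0$, the conditional density of $m\cdot\alpha$ on $\T$ is at most $N^3$. Hence $\EE|L^{-1}\sum_{n=1}^Le(n\,m\cdot\alpha)|^2\le N^3/L$. By Parseval's identity and Chebyshev's inequality, the event
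\begin{equation}\label{eq:bad}
\|G_{\sigma^\circ}\|_\infty\le N^3\quad\text{and}\quad\Big|\frac1L\sum_{n=1}^LG_{\sigma^\circ}(\theta+n\alpha)-\EE_\theta G_{\sigma^\circ}\Big|>\frac1N
\end{equation}
has probability at most $N^{11}/L$.

{\em Step 3: the time average comes from a single test.} Let $U_0^{(n)},U^{(n)}$ be the tests at the phase $\theta+n\alpha$. Replacing $\theta$ by $\theta+n\alpha$ shifts all three arguments of $\D$ by $n$. Therefore
\begin{equation}\label{eq:avg}
\frac1L\sum_{n=1}^LG_\sigma(\theta+n\alpha)=\sum_\n U_*(\n)\D(\n)~,
\end{equation}
where $U_*$ is supported in $[-4T^2,L+4T^2]^3$. With $\nu=\omega_1+\omega_2+\omega_3$, its Fourier transform is
\begin{multline}\label{eq:FT}
\widehat{U_*}(\omega)=\frac1L\sum_{n=1}^Le(n\nu)\,\widehat{U_0^{(n)}}(\omega)\\
+\sum_{N<j\le N^2}\frac{e(-\theta_j)}L\sum_{n=1}^Le(n(\nu-\alpha_j))\,\widehat{U^{(n)}}(-\alpha_j,\omega)~.
\end{multline}
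We give the first term the index $j=0$ and set $\alpha_0=0$. Every term has modulus at most $1$.

To each of the $O(T^8)$ entries of $U_0$ and $U$, attach the polynomial $h(\nu)=L^{-1}\sum_{n=1}^Lh_ne(n\nu)$, where $h_n\in[-1,1]$ is the value of this entry at the phase $\theta+n\alpha$. Let $\mathcal S\subset\T$ be the set where $|h|\ge N^{-3}$ for at least one entry. The $j$-th term of (\ref{eq:FT}) is $O(T^8N^{-3})$ unless $\nu-\alpha_j\in\mathcal S$.

By the large sieve inequality, $\sum_r|h(\nu_r)|^2\le2$ for any $1/L$-separated points $\nu_r$. So $\mathcal S$ is covered by $O(T^8N^6)$ arcs of length $2/L$, and $|\mathcal S-\mathcal S|=O(T^{16}N^{12}/L)$. The set $\mathcal S$ does not depend on the frequencies $\alpha_j$ with $j>N$. Hence, outside an event of probability $N^{17}/L$, no difference $\alpha_j-\alpha_{j'}$ with distinct indices from (\ref{eq:FT}) lies in $\mathcal S-\mathcal S$. In that case, for each $\omega$ at most one index satisfies $\nu-\alpha_j\in\mathcal S$, and
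\begin{equation}\label{eq:Ustar}
\|\widehat{U_*}\|_\infty\le1+O(T^8/N)~.
\end{equation}

{\em Step 4.} There are at most $N^7$ possible values of $(E^\circ,\lambda^\circ)$ with $|E|,\lambda\le T$. The union of all the exceptional events from Steps 2 and 3 thus has probability at most $2N^{-6}$. By Markov's inequality and the Borel--Cantelli lemma, for almost every $\alpha$ and all large $T$, its probability in $\theta$ is at most $1/T$. Outside this union, (\ref{eq:G}), (\ref{eq:mean}), (\ref{eq:avg}) and (\ref{eq:Ustar}) give
\[ \big(1+O(T^8/N)\big)\,\|\D\|_{[-4T^2,L+4T^2]^3}\ge\EE_\theta\V_T+\frac{\lambda X(N)}2\,\EE_\theta\W_T-O(T^CN^{-1/3})~. \]
For large $A$, the errors are absorbed by the factor $1-1/T$, in view of (\ref{eq:base}). The interval $[-4T^2,L+4T^2]$ is shorter than $T'$, and the proposition follows by translating $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
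Let $\alpha$ be as in Proposition~\ref{p:grow}, and suppose that $(E,\lambda)$ is tame. Set
\[ T_0=4~,\qquad T_{i+1}=T_i^{32A}~,\qquad g_i=X(T_i^A)\log T_i~. \]
The divergence of $\sum c_j\log j$ means that $\sum_NX(N)\log N=\infty$, where $N$ runs over the numbers $2^{2^r}$. By regularity, it follows that $\sum g_i=\infty$, and also that $g_{i+1}\ge cg_i$ for large $i$.

Let $v_i$ be the largest number such that $\PP_\theta\{\V_{T_i}\ge v_i\}\ge1-2^{-i}$. By Proposition~\ref{p:grow}, (\ref{eq:base}) and Lemma~\ref{l:W}, for large $i$ we have $v_i>0$ and
\[ v_{i+1}\ge(1-2^{1-i})\big(v_i+c\,g_i\,v_i^{4/3}\big)~. \]
Put $\tilde v_i=v_i\prod_{r\ge i}(1-2^{1-r})$ and $z_i=g_i\tilde v_i^{1/3}$, so that
\[ \tilde v_{i+1}\ge\tilde v_i(1+cz_i)~. \]
If the $z_i$ were bounded, this would imply $\tilde v_{i+1}^{-1/3}\le\tilde v_i^{-1/3}-c'g_i$, which is impossible since $\sum g_i=\infty$. So they are unbounded. But $z_{i+1}\ge c''z_i(1+cz_i)^{1/3}\ge2z_i$ once $z_i$ is large, and hence $z_i\to\infty$. Thus $v_i$ grows faster than any exponential in $i$. This contradicts Proposition~\ref{p:up}, by which $v_i\le(\log T_i)^C\le e^{C'i}$.
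\end{proof}

\section{Proof of Theorem~\ref{thm:3}}

The first assertion follows from Theorem~\ref{thm:1}, since $[V]\le d\log_2(d+2)$.

For the second, let $X=\lambda d\le1$, $T=\lfloor d^{1/100}\rfloor$ and $\epsilon=T^{-2}$. We may assume (\ref{eq:equi}) for $a_1=\dots=a_d=1/d$ and $N=d$, as its probability tends to one. Since $\Sac\subset[-3,3]$, we have
\[ |\Sac|\le2\int_{-4}^4\omega_{E+i\epsilon}(\Sac)\,dE~. \]
It therefore suffices to fix $0<|E|\le4$ and $\omega_0>0$, and to show that the inequality $\omega_z(\Sac)\ge\omega_0$ at $z=E+i\epsilon$ is impossible for large $d$. Suppose that it holds. The constants below depend only on $E$ and $\omega_0$.

Let $u$ be a real potential supported in $Q=[-4T,4T]$, with $\|\widehat u\|_\infty\le X$. By Lemma~\ref{l:phase}, some $b_\theta$ is within $d^{-1/5}$ of $u$ for $|n|\le d^{1/10}$. By the resolvent identity and the Combes--Thomas estimate, the values $M_n^\pm(z)$ for these two potentials differ by $O(\epsilon^2)$ for $n\in Q$, while their imaginary parts are at least $c\epsilon$. The conclusion of Lemma~\ref{l:vd} thus holds for the potential $u$ and $n\in Q$.

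Let $\mathcal B$ be the set of such $u$ with $\|\widehat u\|_\infty\le X/2$. Adding $X/2$ to $u(n)$ leaves $M_n^+$ unchanged and shifts $M_n^-$ by $X/2$. The hyperbolic distance is bounded both before and after this change. Hence $\im M_n^+\ge cX$ for $n\in Q$, and by (\ref{eq:ric})
\begin{equation}\label{eq:Im}
cX\le\im M_n^+\le C/X\qquad(u\in\mathcal B,\ 0\le n\le2T)~.
\end{equation}

We show that $\phi(u)=\log\im M_0^+$ varies too much for (\ref{eq:Im}) to hold. Normalise $\psi=\psi^+$ by $\psi(0)=(\im M_0^+)^{-1/2}$. Then $\partial\phi/\partial u(n)=-y(n)\mathbf 1_{\{n\ge1\}}$, where $y(n)=\im\psi(n)^2$. The current $W(n)=|\psi(n)|^2\im M_n^+$ satisfies
\[ W(0)=1~,\qquad W(n-1)=W(n)\big(1+\epsilon/\im M_n^+\big)~. \]
Since $T\epsilon/X\to0$, we have $1/2\le W(n)\le1$ and $|\psi(n)|^2\le C/X$ for $0\le n\le2T$. Taking imaginary parts in the second identity (\ref{eq:id}), with $z$ in place of $E$, we get
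\[ |E-u(n)|\,|\im\rho(n)|\le C\big(|y(n-1)|+|y(n)|+|y(n+1)|\big)+C\epsilon/X~. \]
Also $(\im\rho(n))^2=W(n)^2+y(n)y(n+1)$. It follows that $|y(n-1)|+|y(n)|+|y(n+1)|\ge c$ whenever $1\le n<2T$ and $|u(n)|\le|E|/2$. By Parseval's identity, the last condition fails for at most $C$ values of $n$. Lemma~\ref{l:hardy}, with intervals of length one, now gives
\[ \|\nabla\phi(u)\|_Q\ge c_1\log T\qquad\text{for all }u\in\mathcal B~. \]

Consequently, the function $\phi(u)+\frac12c_1\|\widehat u\|_\infty\log T$ has no local minimum in the interior of $\mathcal B$. At a point $u_*\in\partial\mathcal B$ where it is minimal,
\[ \phi(0)-\phi(u_*)\ge\tfrac14c_1X\log T~. \]
By (\ref{eq:Im}), the left-hand side is at most $2\log(C/X)\le C\log\log d$. This contradicts the assumption $X\log d/\log\log d\to\infty$. \qed

\end{document}
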